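\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\TT{\mathcal{T}}
\def\GG{\mathcal{G}}
\def\NN{\mathcal{N}}
\def\DD{\mathbf{D}}
\def\eps{\varepsilon}
\def\lt{\langle\tau\rangle}

\begin{document}

\title[The rotating Boussinesq system in a 3D layer]{Global solutions of the inviscid rotating Boussinesq system in a stratified 3D layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Boussinesq system on the $f$-plane is the standard model of a rotating, stably stratified, inviscid fluid. We consider small smooth perturbations of the rest state in a three-dimensional layer, with the usual parity conditions at the lids. The buoyancy frequency $N(z)$ is any smooth profile with values in $(f,2f)$ or in $(f/2,f)$. We prove that the solution remains smooth and small up to time $c/\delta$, where $\delta$ is the size of the initial anomaly of potential vorticity and $c$ does not depend on the amplitude of the waves. If the anomaly vanishes, the solution is global and scatters to linear inertia-gravity waves. No horizontal symmetry is assumed, and the only weighted hypothesis is one angular derivative in $L^2$.
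\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

Two restoring forces act on a resting ocean or atmosphere, the Coriolis force and buoyancy. Together they produce the process known as \emph{geostrophic adjustment}: a disturbance radiates inertia-gravity waves, and leaves behind a slow balanced flow which is determined by its potential vorticity. In particular, a disturbance with no anomaly of potential vorticity should disperse completely. The linear theory is classical \cite{Gill}. The nonlinear theory has been developed through formal expansions \cite{ZRB} and singular limits \cite{BMNZ,EM}. For fixed physical parameters, it asks for long-time and global solutions of a three-dimensional inviscid system.

The system in question is
\begin{equation}\label{Bou}
\partial_tu+u\cdot\nabla u+fe_3\times u+\nabla p=Be_3,\qquad \partial_tB+u\cdot\nabla B=0,\qquad \dv u=0 .
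\end{equation}
Here $u=(v,w)\in\R^2\times\R$ is the velocity, $B$ is the buoyancy and $f>0$ is the Coriolis parameter. The fluid fills the layer $\{(x,z)\in\R^2\times(0,\pi)\}$ between two rigid lids. The rest states are $u=0$, $B=\overline B(z)=\int_0^zN^2$, where $N(z)>0$ is the buoyancy frequency. We write $B=\overline B(z-\zeta)$, so that $\zeta$ is the vertical displacement of the surfaces of constant density. After a change of the pressure, $U=(u,\zeta)=(v,w,\zeta)$ solves
\begin{equation}\label{sys}
\begin{split}
&\partial_tu+u\cdot\nabla u+fe_3\times u+\nabla p=\big(\overline B(z-\zeta)-\overline B(z)\big)e_3,\\
&\partial_t\zeta+u\cdot\nabla\zeta=w,\qquad \dv u=0 .
\end{split}
\end{equation}
We impose $w=\zeta=0$ on the lids by reflection. Thus we work on $D=\R^2\times(\R/2\pi\mathbb Z)$, with
\begin{equation}\label{parity}
v\text{ even in }z,\qquad w,\ \zeta\text{ odd in }z .
\end{equation}
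Throughout the paper $N$ is smooth, even and $2\pi$-periodic, and
\begin{equation}\label{band}
\text{either}\quad f<N(z)<2f\ \text{ for all }z,\qquad\text{or}\quad f/2<N(z)<f\ \text{ for all }z .
\end{equation}

By Ertel's theorem, the \emph{potential vorticity anomaly}
\begin{equation}\label{PV}
q:=(\curl u+fe_3)\cdot\nabla(z-\zeta)-f=\curl_hv-f\partial_z\zeta-\curl u\cdot\nabla\zeta
\end{equation}
is transported by the flow. The subscript $h$ refers to the variable $x$, and $\curl_hv=\partial_1v_2-\partial_2v_1$. The system is also invariant under rotations about the vertical axis. With $x^\perp=(-x_2,x_1)$, their generator is
\[
\Omega U:=x^\perp\cdot\nabla_hU-(v^\perp,0,0),\qquad \Omega q:=x^\perp\cdot\nabla_hq .
\]

\begin{theorem}\label{Main}
Assume \eqref{band} and let $s\ge100$ be an even integer. There are $\eps_0,c,C>0$, depending only on $f,N,s$, with the following property. Let $U_0$ satisfy \eqref{parity}, $\dv u_0=0$ and
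\[
\eps:=\|U_0\|_{H^s}+\|\Omega U_0\|_{L^2}\le\eps_0,
\]
and set
\[
\delta:=\|q_0\|_{H^{s-1}}+\|q_0\|_{\dot H^{-1}}+\|\Omega q_0\|_{\dot H^{-1}} .
\]

(i) The system \eqref{sys} has a unique solution $U\in C([0,c/\delta):H^s)$ with $U(0)=U_0$. Let $G(t)$ be the geostrophic flow with linear potential vorticity $q(t)$, see \eqref{WGH}. Then, for $0\le t<c/\delta$,
\begin{equation}\label{concl}
\begin{split}
&\|U(t)\|_{H^s}+\|\Omega U(t)\|_{L^2}+\Big(\int_0^t\|U-G\|_{W^{6,\infty}}^2\,dt'\Big)^{1/2}\le C\eps,\\
&\|G(t)\|_{H^3}\le C\delta .
\end{split}
\end{equation}

(ii) If $q_0=0$, then the solution is global, $G=0$, and $\|U(t)\|_{W^{6,\infty}}\to0$ as $t\to\infty$. Moreover, there is a solution $U_{\rm lin}\in C(\R:H^s)$ of the linearized system such that
\[
\lim_{t\to\infty}\|U(t)-U_{\rm lin}(t)\|_{H^{s-1}}=0 .
\]
\end{theorem}

Small inertia-gravity waves therefore never break on their own, and the guaranteed lifespan is the turnover time of the balanced flow. To our knowledge, no global stability result was available for \eqref{Bou} in three dimensions, even when $N$ is constant.

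\begin{remark}
Some comments on the hypotheses are in order.
\begin{itemize}
\item One always has $\delta\lesssim\eps$, and the local theory gives the lifespan $c/\eps$. The theorem requires no other relation between $\delta$ and $\eps$.
\item Data with $q_0=0$ are plentiful. One can take $\zeta_0=0$ and $u_0=(\nabla_h\partial_z\phi,-\Delta_h\phi)$, for any small $\phi\in C_c^\infty(D)$ which is odd in $z$. In fact every small wave field has such a completion, see Remark \ref{data}.
\item Condition \eqref{parity} and the evenness of $N$ are compatibility conditions at the lids. They hold, for example, if near the lids the data vanish and $N$ is constant. There is no analyticity, monotonicity or genericity assumption on $N$.
\item Condition \eqref{band} describes weak stratification, as in the deep ocean. It rules out resonant triads of waves, and also the case $N\equiv f$, which has no dispersion. We do not treat the resonant regime, and for $\delta>0$ we make no claim beyond time $c/\delta$.
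\end{itemize}
\end{remark}

\subsection{Related and simplified models}

\subsubsection{Rotation or stratification alone}
Without stratification, \eqref{Bou} is the Euler--Coriolis system. On $\R^3$, small localized solutions are global, by work of Guo, Pausader and Widmayer \cite{GPW} in the axisymmetric case and of Ren and Tian \cite{RT} in general. Without rotation, and for constant $N$, the rest state on $\R^2$ is stable up to time $\eps^{-4/3}$ by Elgindi and Widmayer \cite{EW}, and up to time $\eps^{-2}$ by Jurja and Widmayer \cite{JW}. The limit $N\to\infty$ on $\R^3$ is studied in \cite{Wi,Ta}. For a layer with variable $N$, Desjardins, Lannes and Saut \cite{DLS} developed the local theory and the decomposition into vertical modes.

\subsubsection{Vertical slices}
The absence of resonant triads for constant $N\in(f/2,2f)$ is well known, see for example \cite{SW}. It was recently exploited for flows that do not depend on $x_2$. This is the earlier result closest to ours.

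\begin{theorem}[Del Zotto, Melzi and Xiang \cite{DMX}]
Let $N\ne f$ be a constant in $(f/2,2f)$ and let $s>5$. Consider perturbations of the rest state that depend only on $(x_1,z)\in\R^2$, have small size $\eps$ in $H^s\cap\dot B^3_{1,1}$, and have no potential vorticity anomaly. They remain of size $\eps$ in $H^s$ up to time $c\eps^{-2}$.
\end{theorem}

An anomaly of size $\eps^2$ is also allowed in \cite{DMX}. These slices have infinite energy in three dimensions, so they are not covered by Theorem \ref{Main}.

\subsubsection{Other fluids with a transported vorticity}
We use a device from plasma physics: on the invariant class where a transported generalized vorticity vanishes, the equations become purely dispersive. It led to global solutions of the Euler--Poisson system in Guo \cite{Guo}, of the two-fluid Euler--Maxwell system in Guo, Ionescu and Pausader \cite{GIP}, and of the rotating shallow water system in Cheng and Xie \cite{CX}. A lifespan $c/\delta$ in terms of the vorticity alone was obtained by Ionescu and Lie \cite{IL} for the one-fluid Euler--Maxwell system; see also \cite{Sun,GP}. In these problems the linear flow is given by explicit Fourier multipliers.

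\subsection{Description of the method}

When $N$ varies, the linear flow does not commute with $\partial_z$ and does not conserve the usual Sobolev norms. It has infinitely many dispersion relations $\omega_n(|\xi|)$, defined implicitly by a Sturm--Liouville problem, and we do not know where or to what order $\omega_n''$ vanishes.

\subsubsection{Choice of the norms}
We find a second order \emph{differential} operator $\TT$ which commutes with the linearized flow and annihilates the pressure (Lemma \ref{symm}). Its powers give local high order energies that the linear flow conserves exactly. Decay is measured only in $L^2_tW^{6,\infty}$.

\subsubsection{Analysis of the nonlinear terms}
With this much decay, the quadratic terms in the equation and the cubic terms in the energy identities have to be removed. We use normal forms \cite{Sh} and modified energies \cite{HITW}. The corrections are defined by averaging along the linear flow against a fixed filter function, so no bilinear symbols appear. A related integral formula is used in \cite{DMX}, and such filters are familiar for gapped quantum systems \cite{HW}. No derivative is lost in the energy estimates, because the linear flow commutes with $u\cdot\nabla$ up to a bounded operator. Every resonant term contains a geostrophic factor, which by \eqref{PV} is either controlled by $q$ or quadratic.

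\subsubsection{Analysis of the dispersion relations}
The $L^2_tL^\infty_x$ estimate fails in two dimensions even for the Schr\"odinger equation \cite{MS}, but it is restored by angular regularity \cite{Tao,MNNO}. For a single angular harmonic, a lower bound on the group velocity gives this estimate on each dyadic annulus. To sum over the annuli we need some curvature, but very little. We apply Cartan's estimate to a resultant, a tool known from the theory of quasi-periodic operators \cite{GS}. At frequency $K$ it yields a gain $e^{CK}\Lambda^{-c/K^5}$ on the annulus of radius $\Lambda$. Only polynomially many annuli escape this gain, so the sum costs a fixed number of derivatives.

\subsubsection{Organization of the paper}
Section \ref{local} recalls the local theory, and Section \ref{linear} describes the linear flow. In Section \ref{props} we state three propositions and deduce Theorem \ref{Main}. The two nonlinear propositions are proved in Sections \ref{secNF}--\ref{secE}. The appendices contain the linear estimates.

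\section{Product estimates and the local existence theory}\label{local}

A \emph{field} is a map $V=(V^u,V^\zeta)=(V^v,V^w,V^\zeta)$ on $D$ with the parity \eqref{parity}. We identify $e_3$ with $(0,1,0)$. We write
\[
\|V\|_j=\|V\|_{H^j},\qquad |V|_j=\|V\|_{W^{j,\infty}},\qquad [V]=\|\nabla V\|_{L^\infty}.
\]
By parity, $|V^w|_0+|V^\zeta|_0\lesssim[V]$. The average of $V$ in $z$ is denoted by $\overline V$. The norm $\|h\|_{\dot H^{-1}}$ is the supremum of $|\int h\phi|$ over $\phi\in C_c^\infty(D)$ with $\|\nabla\phi\|_0\le1$. We set $m=s/2$. Implicit constants may depend on $f,N,s$.

The Gagliardo--Nirenberg inequalities \cite[Chapter 13, \S3]{Tay} give
\begin{equation}\label{GN}
\|\partial^{\alpha_1}h_1\cdots\partial^{\alpha_r}h_r\|_0\lesssim\sum_i\|h_i\|_n\prod_{l\ne i}|h_l|_0\qquad\text{if }\sum_i|\alpha_i|\le n .
\end{equation}
Applying this to first derivatives, we get
\begin{equation}\label{GN1}
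\|\partial^{\alpha_1}h_1\cdots\partial^{\alpha_r}h_r\|_0\lesssim\sum_i\|h_i\|_s\prod_{l\ne i}|h_l|_1\qquad\text{if }\sum_i(|\alpha_i|-1)_+\le s-1 .
\end{equation}

Let $r_\vartheta$ be the rotation of $\R^2$ by the angle $\vartheta$, and let
\[
R_\vartheta V(x,z)=(r_{-\vartheta}V^v,V^w,V^\zeta)(r_\vartheta x,z).
\]
This group has generator $\Omega$. We choose Sobolev norms that are invariant under it.

\begin{proposition}\label{LWP}
Let $U_0\in H^s$ be a field with $\dv u_0=0$.

(i) There is a unique maximal solution $U\in C([0,T^*):H^s)$ of \eqref{sys}. If $T^*<\infty$, then $\|U(t)\|_s$ is unbounded. Moreover $(\partial_t+u\cdot\nabla)q=0$.

(ii) If $U_0,\Omega U_0\in H^\infty$, then $U,\Omega U\in C^1([0,T^*):H^\infty)$. We call such solutions \emph{smooth}.
\end{proposition}

\begin{proof}
The Coriolis and buoyancy terms have order zero, so existence, uniqueness and persistence of regularity follow from the energy method for the Euler equations \cite[Chapter 3]{MB}. The absolute vorticity $\varpi=\curl u+fe_3$ satisfies
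\[
(\partial_t+u\cdot\nabla)\varpi=\varpi\cdot\nabla u+\nabla B\times e_3 .
\]
The function $z-\zeta$ is transported and its gradient is parallel to $\nabla B$. Hence $\varpi\cdot\nabla(z-\zeta)$ is transported. Finally, $R_\vartheta U$ is also a solution, and the claim on $\Omega U$ follows from energy estimates for $(R_\vartheta U-U)/\vartheta$.
\end{proof}

\section{Derivation of the wave--vortex system}\label{linear}

We use the scalar product $\langle V_1,V_2\rangle=\int_D(V_1^u\cdot V_2^u+N^2V_1^\zeta V_2^\zeta)$. Let $\PP$ be the Leray projection, acting on $V^u$, and let
\[
J(v,w,\zeta)=(-fv^\perp,-N^2\zeta,w),\qquad L=\PP J\PP .
\]
The operator $L$ is skew-adjoint and bounded on every $H^j$. The system \eqref{sys} reads
\begin{equation}\label{eq}
\partial_tU=LU+\PP\NN,\qquad \NN=Q(U,U)+\mathcal C,
\end{equation}
where
\[
Q(V_1,V_2)=-V_1^u\cdot\nabla V_2+NN'V_1^\zeta V_2^\zeta e_3,\qquad \mathcal C=\zeta^3\rho(z,\zeta)e_3,
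\]
and $\rho$ is a smooth function, periodic in $z$.

The linear potential vorticity and the geostrophic fields are
\[
\ell V=\curl_hV^v-f\partial_zV^\zeta,\qquad \Gamma\psi=(\nabla_h^\perp\psi,0,-fN^{-2}\partial_z\psi).
\]
We have $\langle V,\Gamma\psi\rangle=-\int\psi\,\ell V$. We also have $J\Gamma\psi=(f\nabla\psi,0)$, so $L\Gamma=0$. The operator
\[
\mathcal D:=\ell\Gamma=\Delta_h+\partial_zf^2N^{-2}\partial_z
\]
is elliptic. By the Lax--Milgram lemma and elliptic regularity, $\GG:=\Gamma\mathcal D^{-1}$ satisfies
\begin{equation}\label{Gell}
\|\GG h\|_0\lesssim\|h\|_{\dot H^{-1}},\qquad \|\GG h\|_j\lesssim\|h\|_{\dot H^{-1}}+\|h\|_{j-1}\quad(j\ge1).
\end{equation}
A field $W\in L^2$ is a \emph{wave} if $\dv W^u=0$ and $\ell W=0$. The orthogonal projection on waves is $\Pi=\PP-\GG\ell$. The operator $L$ vanishes on the range of $1-\Pi$, so it commutes with $\Pi$. We set $S(\tau)=e^{\tau L}\Pi$. All of these operators commute with $R_\vartheta$. By \eqref{PV}, a solution decomposes as
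\begin{equation}\label{WGH}
U=W+G+H,\qquad W:=\Pi U,\qquad G:=\GG q,\qquad H:=\GG(\curl u\cdot\nabla\zeta).
\end{equation}

Let $M=N^2-f^2$. By \eqref{band}, $M$ has a constant sign $\sigma\in\{\pm1\}$. For a field $V=(v,w,\zeta)$ we define
\begin{equation}\label{defT}
\begin{split}
Y&=\partial_zv-\nabla_hw+f\nabla_h^\perp\zeta,\\
\TT V&=\Big(\partial_z(M^{-1}Y),\ -M^{-1}\dv_hY,\ M^{-1}\big(\Delta\zeta+fN^{-2}\partial_z\ell V\big)\Big).
\end{split}
\end{equation}

\begin{lemma}\label{symm}
We have $\TT=\TT\PP=\PP\TT$, $\TT L=L\TT$ and $\ell\TT V=\partial_z(N^{-2}\partial_z\ell V)$. Moreover, for $j\ge1$ and every field $V\in H^{2j}$,
\begin{equation}\label{Tell}
\|V\|_{2j}\lesssim\|\TT^jV\|_0+\|V\|_0+\|\ell V\|_{2j-1}+\|\dv V^u\|_{2j-1}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\TT V=(\tilde v,\tilde w,\tilde\zeta)$. The vector field $(\tilde v,\tilde w)$ is divergence free, and $Y$ and $\ell V$ vanish if $V=(\nabla p,0)$. This proves the first claim. With $u=(v,w)$, a direct calculation gives
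\begin{equation}\label{Yid}
\begin{split}
&\curl_hY=f\Delta\zeta+\partial_z\ell V,\qquad \dv_hY=-\Delta w+\partial_z\dv u,\\
&\partial_zY=\Delta v-\nabla_h\dv u-\nabla_h^\perp\ell V .
\end{split}
\end{equation}
The first identity shows that $\ell\TT V=\partial_z\big(M^{-1}(1-f^2N^{-2})\partial_z\ell V\big)$, which is the third claim.

For the second claim we may assume that $\dv u=0$. Then $\ell LV=-f\dv u=0$. The quantity $Y$ associated with $LV$ is
\begin{equation}\label{Ydot}
\dot Y=-f\partial_zv^\perp+N^2\nabla_h\zeta+f\nabla_h^\perp w=-fY^\perp+M\nabla_h\zeta .
\end{equation}
Hence the first component of $\TT LV$ is $-f\tilde v^\perp+\nabla_h\partial_z\zeta$. The second is
\[
-fM^{-1}\curl_hY-\Delta_h\zeta=-M^{-1}(N^2\Delta\zeta+f\partial_z\ell V)+\partial_z^2\zeta=-N^2\tilde\zeta+\partial_z^2\zeta,
\]
and the third is $M^{-1}\Delta w=\tilde w$. Thus $\TT LV=J\TT V+(\nabla\partial_z\zeta,0)$. Applying $\PP$, we get $\TT LV=L\TT V$.

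By \eqref{Yid}, $\TT V-M^{-1}\Delta V$ is a first order expression in $V$, $\ell V$ and $\dv u$. Therefore
\[
\|V\|_{n+2}\lesssim\|\TT V\|_n+\|V\|_{n+1}+\|\ell V\|_{n+1}+\|\dv u\|_{n+1}.
\]
We apply this to $V,\TT V,\dots,\TT^{j-1}V$ and use the first and third claims. This gives \eqref{Tell} with $\|V\|_{2j-1}$ in place of $\|V\|_0$, and we conclude by interpolation.
\end{proof}

For $\mu\ge0$, let $\lambda_1(\mu)<\lambda_2(\mu)<\cdots$ and $\varphi_1,\varphi_2,\dots$ be the eigenvalues and eigenfunctions of
\begin{equation}\label{SL}
-\varphi''+\mu\varphi=\lambda|M|\varphi,\qquad\varphi(0)=\varphi(\pi)=0 .
\end{equation}
By the min-max principle, $\lambda_n(\mu)\approx n^2+\mu$ and $\lambda_n(\mu)>\mu/\max|M|$. The dispersion relations are
\begin{equation}\label{omega}
\omega_n(k):=\big(f^2+\sigma k^2/\lambda_n(k^2)\big)^{1/2}.
\end{equation}
They take values in $[\omega_-,\omega_+]$, where $\omega_-=\min(f,\min N)$ and $\omega_+=\max(f,\max N)$. By \eqref{band},
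\begin{equation}\label{gap}
\gamma:=2\omega_--\omega_+\in(0,\omega_-].
\end{equation}

\begin{lemma}\label{modes}
Take the Fourier transform in $x$, and fix a frequency $\xi$ with $k=|\xi|>0$. The waves at frequency $\xi$ have an orthogonal basis $e_n^\pm(\xi)$, $n\ge1$, such that
\[
Le_n^\pm=\pm i\omega_n(k)e_n^\pm,\qquad \TT e_n^\pm=-\sigma\lambda_n(k^2)e_n^\pm .
\]
\end{lemma}

\begin{proof}
A wave satisfies $\dv_hv=-\partial_zw$ and $\curl_hv=f\partial_z\zeta$. So the waves at frequency $\xi$ are parametrized by $(w,\zeta)\in H^1_0(0,\pi)^2$. By \eqref{Yid}, $\TT$ acts on $(w,\zeta)$ as $M^{-1}\Delta$. By \eqref{Yid} and \eqref{Ydot}, $L$ maps $(w,\zeta)$ to $(\dot w,w)$, where
\[
\Delta\dot w=-\dv_h\dot Y=-f^2\Delta\zeta+Mk^2\zeta .
\]
If $\zeta=\varphi_n$, with $\mu=k^2$, then $M\zeta=-\sigma\lambda_n^{-1}\Delta\zeta$, so $\dot w=-\omega_n^2\varphi_n$. We take $(w,\zeta)=(\pm i\omega_n\varphi_n,\varphi_n)$. These vectors are complete because the $\varphi_n$ are complete in $H^1_0$. They are orthogonal because the eigenvalues $\pm i\omega_n(k)$ are distinct.
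\end{proof}

The next proposition collects the properties of $S$ that we need.

\begin{proposition}\label{Sprop}
The operators $S(\tau)$ commute with $\TT$. For all $\tau\in\R$,
\begin{align}
&\|S(\tau)V\|_j\lesssim_j\|V\|_j&&(j\in\mathbb Z),\label{S2}\\
&|S(\tau)V|_j\lesssim_j\lt^2|V|_{j+2},\qquad|\GG(h-\overline h)|_j\lesssim_j|h|_{j+2}&&(j\ge0),\label{Sinf}\\
&\|[u\cdot\nabla,S(\tau)]V\|_0\lesssim\lt|u|_1\|V\|_0&&(\dv u=0).\label{Scomm}
\end{align}
\end{proposition}

\begin{proof}
By Lemma \ref{modes}, the kernel of $L$ is exactly the range of $1-\Pi$. By Lemma \ref{symm}, $\TT$ preserves this kernel and the space of waves. So it commutes with $\Pi$ and with $S(\tau)$. For even $j\ge0$, \eqref{S2} now follows from \eqref{Tell}. The other cases follow by interpolation and duality. The bounds \eqref{Sinf} and \eqref{Scomm} are proved in Appendix \ref{appA}.
\end{proof}

\section{Main definitions and propositions}\label{props}

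\begin{definition}
For a solution $U$ on $[0,T]$ we let $Z=\Omega U$ and
\begin{align*}
E&=\sup_{[0,T]}\big(\|U\|_s+\|Z\|_0\big),& a(t)&=|U|_6,\\
b(t)&=\|q\|_{\dot H^{-1}}+\|q\|_{s-1}+\|\Omega q\|_{\dot H^{-1}},& g(t)&=\|q\|_{\dot H^{-1}}+\|q\|_2 .
\end{align*}
For a field $F$ we let
\[
\|F\|_X=\|F\|_{s-2}+\sup_{0<\vartheta\le1}\vartheta^{-3/4}\|R_\vartheta F-F\|_{-2}.
\]
\end{definition}

Clearly $a\lesssim E$ and $\|F\|_X\lesssim\|F\|_{s-2}+\|\Omega F\|_{-2}$. By \eqref{Gell},
\begin{equation}\label{Gb}
|G|_1\lesssim\|G\|_3\lesssim g,\qquad\|G\|_s+\|\Omega G\|_0\lesssim b .
\end{equation}

The first proposition is linear, and is proved in Appendix \ref{appB}.

\begin{proposition}\label{Str}
For every field $F$ we have $\|S(t)F\|_{L^2(\R:W^{6,\infty})}\lesssim\|F\|_X$.
\end{proposition}

The second one removes the quadratic interactions of waves.

\begin{proposition}\label{NF}
Let $U\in C([0,T]:H^s)$ be a solution with $E\le1$. There are waves $\mathcal B(t)$ and $F(t)$, depending only on $U(t)$, such that
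\[
(\partial_t-L)(W+\mathcal B)=F,\qquad\|\mathcal B\|_X\lesssim aE,\qquad\|F\|_X\lesssim(a^2+g)E+ab .
\]
\end{proposition}

The third one is the bootstrap estimate.

\begin{proposition}\label{Boot}
There is $\eta\in(0,1)$ with the following property. If $U$ is a smooth solution on $[0,T]$ and
\begin{equation}\label{hyp}
E+\int_0^T(a^2+g)\,dt\le\eta,\qquad\delta T\le\eta,
\end{equation}
then
\begin{equation}\label{imp}
E+\|U-G\|_{L^2([0,T]:W^{6,\infty})}+\int_0^Ta^2\,dt\lesssim\eps,\qquad\sup_{[0,T]}g\lesssim\delta .
\end{equation}
\end{proposition}

\subsection{Proof of Theorem \ref{Main}}
Suppose first that $U_0,\Omega U_0\in H^\infty$. The bounds \eqref{imp} imply
\[
E+\int_0^T(a^2+g)\,dt\le C_0(\eps+\delta T)
\]
for some $C_0\ge1$. We choose $\eps_0$ and $c$ so that $C_0(2\eps_0+c)\le\eta/2$. By continuity and Proposition \ref{LWP}, if $\eps\le2\eps_0$ and $\delta T\le c$, then the solution exists on $[0,T]$ and satisfies \eqref{imp}. In view of \eqref{Gb}, this gives \eqref{concl}.

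For general data we apply a radial mollifier. It commutes with $\Omega$ and preserves the constraints. The resulting parameters satisfy $\eps_n\to\eps$ and $\delta_n\to\delta$, see \eqref{divform} below. For any finite $T<c/\delta$ and large $n$, the corresponding solutions satisfy \eqref{concl} on $[0,T]$. They converge in $C([0,T]:L^2)$, by the energy estimate for differences, and the bounds pass to the limit. Proposition \ref{LWP} completes the proof of (i).

If $q_0=0$, then $g=b=0$. The function $a$ is square integrable by \eqref{concl} and Lipschitz by \eqref{eq}, so $a(t)\to0$. Proposition \ref{NF} gives $F\in L^1([0,\infty):H^{s-2})$. Hence $S(-t)(W+\mathcal B)(t)$ converges in $H^{s-2}$ to a wave $W_\infty$. By Proposition \ref{NF} and \eqref{H1} below, $\|\mathcal B\|_{s-2}+\|H\|_{s-2}\lesssim a\eps\to0$. Therefore $U(t)-e^{tL}W_\infty\to0$ in $H^{s-2}$. By \eqref{S2} and weak compactness $W_\infty\in H^s$, and (ii) follows by interpolation. \qed

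\section{Proof of Proposition \ref{NF}: the normal form}\label{secNF}

We start with the part of the geostrophic flow that is generated by the waves.

\begin{lemma}\label{Hlem}
For $2\le p<\infty$ we have
\begin{align}
&\|H\|_s+\|\Omega H\|_0\lesssim aE,\label{H1}\\
&|H-\overline H|_2+|\nabla\overline H|_1\lesssim a^2,\qquad\|\overline H\|_{L^p}\lesssim_pa^{2-2/p}E^{2/p}.\label{H2}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{H1} follows from \eqref{Gell}, \eqref{GN} and the identities
\begin{equation}\label{divform}
\curl u\cdot\nabla\zeta=\dv(\zeta\curl u),\qquad\Omega(\curl u\cdot\nabla\zeta)=\dv(Z^u\times\nabla\zeta+Z^\zeta\curl u).
\end{equation}
The bound on $H-\overline H$ follows from \eqref{Sinf}. Next,
\[
\overline H=(\nabla_h^\perp\Delta_h^{-1}\dv_hA,0,0),\qquad A=\overline{\zeta(\curl u)_h}.
\]
The Littlewood--Paley piece of $\overline H$ at frequency $2^l$ is bounded by $C\min(1,2^{-3l})|A|_3$. Summing over $l\in\mathbb Z$, we get $|\nabla\overline H|_1\lesssim a^2$. Finally, the Riesz transforms are bounded on $L^p$, so $\|\overline H\|_{L^p}\lesssim a\|\zeta\|_{L^p}\lesssim a^{2-2/p}E^{2/p}$.
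\end{proof}

\begin{remark}\label{data}
The identities \eqref{divform} also show that $\delta\lesssim\eps$. Their polarized form shows that the bilinear map $\GG(\curl V_1^u\cdot\nabla V_2^\zeta)$ is bounded for the norm $\|V\|_s+\|\Omega V\|_0$. For a small wave $W_0$, the equation $U_0=W_0+\GG(\curl u_0\cdot\nabla\zeta_0)$ therefore has a unique small solution. It satisfies $\Pi U_0=W_0$ and $q_0=0$.
\end{remark}

Fix a real Schwartz function $\chi$ with $\int\chi=1$ whose Fourier transform is supported in $(-\gamma,\gamma)$. Let $\chi_1(\tau)=\int_\tau^\infty\chi$ for $\tau>0$, and $\chi_1(\tau)=-\int_{-\infty}^\tau\chi$ for $\tau<0$. Then $\chi_1$ is bounded and decays rapidly. If $\Phi$ and $\Phi'$ have polynomial growth, integration by parts gives
\begin{equation}\label{filter}
\Phi(0)=\int\chi\Phi\,d\tau-\int\chi_1\Phi'\,d\tau .
\end{equation}

\begin{lemma}\label{nonres}
Let $r\in\{1,3\}$, and let $\mathfrak m$ be a bounded $r$-linear form on a product of spaces $H^{2j}$, $j\ge0$. Then
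\[
\int\chi(\tau)\,\mathfrak m\big(S(\tau)V_1,\dots,S(\tau)V_r\big)\,d\tau=0 .
\]
\end{lemma}

\begin{proof}
In Lemma \ref{modes}, replace $\omega_n(k)$ by the nearest point of a finite subset of $[\omega_-,\omega_+]$ of mesh $\nu$. By \eqref{Tell}, this changes $S(\tau)$ by $O(\nu|\tau|)$ as an operator on $H^{2j}$. The form becomes a finite combination of exponentials $e^{i\tau\omega}$, where $\omega$ is a sum of $r$ elements of $\pm[\omega_-,\omega_+]$. By \eqref{gap} we have $|\omega|\ge\gamma$, so the integral vanishes. Now let $\nu\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{NF}]
Let $W_\tau(t)=S(\tau)U(t)$ and $\NN_\tau(t)=S(\tau)\NN(t)$, so that $(\partial_t-\partial_\tau)W_\tau=\NN_\tau$. Define
\[
\Phi(t,\tau)=S(-\tau)Q(W_\tau,W_\tau),\qquad\mathcal B=\int\chi_1\Phi\,d\tau .
\]
We have $(\partial_t-\partial_\tau-L)\Phi=S(-\tau)\big(Q(\NN_\tau,W_\tau)+Q(W_\tau,\NN_\tau)\big)$. Since $\langle\Phi,V\rangle=\langle Q(W_\tau,W_\tau),S(\tau)V\rangle$, Lemma \ref{nonres} gives $\int\chi\Phi\,d\tau=0$. It follows from \eqref{filter} and \eqref{eq} that $(\partial_t-L)(W+\mathcal B)=F$, where
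\begin{equation}\label{Fdef}
\begin{split}
F={}&\int\chi_1(\tau)S(-\tau)\big(Q(\NN_\tau,W_\tau)+Q(W_\tau,\NN_\tau)\big)\,d\tau+\Pi\mathcal C\\
&+\Pi\big(Q(G+H,U)+Q(W,G+H)\big).
\end{split}
\end{equation}
The operators $S(\tau)$ are uniformly bounded on $X$. We use the Leibniz rule $\Omega Q(V_1,V_2)=Q(\Omega V_1,V_2)+Q(V_1,\Omega V_2)$ and the bounds
\begin{equation}\label{Qb}
\begin{split}
&\|Q(V_1,V_2)\|_{j-1}\lesssim|V_1|_1\|V_2\|_j+\|V_1\|_j|V_2|_1\qquad(1\le j\le s),\\
&\|Q(V_1,V_2)\|_{-j-1}+\|Q(V_2,V_1)\|_{-j-1}\lesssim|V_1|_{j+1}\|V_2\|_{-j}\qquad(j=0,1).
\end{split}
\end{equation}
The first follows from \eqref{GN}, and the second by duality.

\textbf{Step 1: the cubic terms.} By \eqref{GN} and the chain rule, $\|\mathcal C\|_s+\|\Omega\mathcal C\|_0\lesssim a^2E$. Proposition \ref{Sprop} and \eqref{Qb} give
\begin{equation}\label{Wtau}
\begin{aligned}
&\|W_\tau\|_s+\|\Omega W_\tau\|_0\lesssim E,&&|W_\tau|_4\lesssim\lt^2a,\\
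&\|\NN_\tau\|_{s-1}+\|\Omega\NN_\tau\|_{-1}\lesssim aE,\qquad&&|\NN_\tau|_2\lesssim\lt^2a^2 .
\end{aligned}
\end{equation}
By \eqref{Qb} again, $\|\mathcal B\|_X\lesssim aE$, and the first line of \eqref{Fdef} is $O(a^2E)$ in $X$.

\textbf{Step 2: the geostrophic terms.} Let $V=G+H-\overline H$. By \eqref{Gb} and Lemma \ref{Hlem}, we have $|V|_1\lesssim g+a^2$ and $\|V\|_s+\|\Omega V\|_0\lesssim b+aE$. Hence
\[
\|Q(V,U)\|_X+\|Q(W,V)\|_X\lesssim(g+a^2)E+ab .
\]
The term $Q(W,\overline H)=-W^u\cdot\nabla\overline H$ involves only $\nabla\overline H$. Its norm in $X$ is bounded by
\[
C|\nabla\overline H|_0E+C|W|_1\big(\|\overline H\|_s+\|\Omega\overline H\|_0\big)\lesssim a^2E .
\]

\textbf{Step 3: advection by the mean flow.} It remains to bound $\overline H^u\cdot\nabla U$. This needs a separate argument, since \eqref{H2} does not include $p=\infty$. Let $|\alpha|\le s-2$. By \eqref{GN}, $\|[\partial^\alpha,\overline H^u\cdot\nabla]U\|_0\lesssim a^2E$. Let $1/r=1/2-1/(2s)$. By \eqref{H2} and the Gagliardo--Nirenberg inequality,
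\[
\|\overline H^u\cdot\nabla\partial^\alpha U\|_0\lesssim\|\overline H\|_{L^{2s}}\|U\|_{W^{s-1,r}}\lesssim a^{2-1/s}E^{1/s}\cdot a^{1/s}E^{1-1/s}=a^2E .
\]
Next we write
\[
(R_\vartheta-1)(\overline H^u\cdot\nabla U)=(R_\vartheta\overline H-\overline H)^u\cdot\nabla R_\vartheta U+\dv\big(\overline H^u\otimes(R_\vartheta U-U)\big).
\]
The first term is $O(\vartheta a^2E)$ in $L^2$, by \eqref{H1}. The field $R_\vartheta U-U$ is $O(a)$ in $L^\infty$ and $O(\vartheta E)$ in $L^2$. So the $H^{-1}$ norm of the second term is at most
\[
C\|\overline H\|_{L^8}\|R_\vartheta U-U\|_{L^{8/3}}\lesssim a^{7/4}E^{1/4}\cdot a^{1/4}(\vartheta E)^{3/4}=\vartheta^{3/4}a^2E .\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{Boot}, I: the potential vorticity}\label{secPV}

In this section and the next, $U$ is a smooth solution satisfying \eqref{hyp}. Implicit constants do not depend on $T$ or $\eta$, and $\eta$ is taken small enough to absorb terms. Note that $\delta\lesssim\eps\le\eta$.

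\subsection{Averaging along the flow}
Let $Z_\tau=S(\tau)Z=\Omega W_\tau$, and introduce the derivation
\[
\DD=\partial_t+u\cdot\nabla-\partial_\tau .
\]
We have $\DD q=0$ and
\begin{equation}\label{Dcomm}
\DD\partial^\alpha h=\partial^\alpha\DD h-[\partial^\alpha,u\cdot\nabla]h .
\end{equation}
By Lemma \ref{symm}, each of the fields $V\in\{U,\TT^mU,Z\}$ satisfies
\begin{equation}\label{Veq}
\partial_tV=LV+\PP(-u\cdot\nabla V+F_V),
\end{equation}
where
\begin{equation}\label{FV}
F_U=NN'\zeta^2e_3+\mathcal C,\qquad F_{\TT^mU}=\TT^mF_U-[\TT^m,u\cdot\nabla]U,\qquad F_Z=\Omega F_U-Z^u\cdot\nabla U .
\end{equation}
Since $\TT^m$ is a differential operator of order $s$ whose coefficients depend only on $z$, \eqref{GN1} gives $\|F_V\|_0\lesssim aE$ in all three cases.

\begin{lemma}\label{DW}
We have $|\DD W_\tau|_2\lesssim\lt^2a^2$ and $\|\DD W_\tau\|_s+\|\DD Z_\tau\|_0\lesssim\lt^2aE$.
\end{lemma}

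\begin{proof}
The first bound follows from $\DD W_\tau=\NN_\tau+u\cdot\nabla W_\tau$ and \eqref{Wtau}. For $V$ as in \eqref{Veq},
\[
\DD S(\tau)V=[u\cdot\nabla,S(\tau)]V+S(\tau)F_V .
\]
By \eqref{Scomm}, this is $O(\lt aE)$ in $L^2$. In particular, $\DD Z_\tau$ and $\DD W_\tau$ satisfy the required bound in $L^2$. Since $W_\tau$ is a wave and $\TT$ commutes with $S(\tau)$,
\[
\TT^m\DD W_\tau=\DD S(\tau)\TT^mU+[\TT^m,u\cdot\nabla]W_\tau,
\]
\[
\ell\DD W_\tau=[\ell,u\cdot\nabla]W_\tau,\qquad\dv\DD W_\tau^u=[\dv,u\cdot\nabla]W_\tau^u .
\]
By \eqref{GN1} and \eqref{Wtau}, the first expression is $O(\lt^2aE)$ in $L^2$, and the other two are $O(\lt^2aE)$ in $H^{s-1}$. We conclude by \eqref{Tell}.
\end{proof}

\begin{lemma}\label{avg}
Let $I(t,\tau)=\int_D\Psi(t,\tau,x,z)\,dxdz$ be, for each fixed $t$, a linear or trilinear form in $W_\tau,Z_\tau$ as in Lemma \ref{nonres}. Assume that $|I|\le A_0$ and $\|\DD\Psi\|_{L^1(D)}\le\lt^4A_1(t)$. Then, for $t_1,t_2\in[0,T]$,
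\[
\Big|\int_{t_1}^{t_2}I(t,0)\,dt\Big|\lesssim A_0+\int_0^TA_1\,dt .
\]
\end{lemma}

\begin{proof}
Since $\dv u=0$, we have $(\partial_t-\partial_\tau)I=\int_D\DD\Psi$. Lemma \ref{nonres} and \eqref{filter} give
\[
I(t,0)=-\frac d{dt}\int\chi_1I\,d\tau+\int\chi_1\int_D\DD\Psi\,dxdz\,d\tau,
\]
and we integrate in $t$.
\end{proof}

\subsection{Transported scalars}

\begin{lemma}\label{transp}
Let $\phi\in C([0,T]:H^\infty)$ satisfy $(\partial_t+u\cdot\nabla)\phi=0$, and let $j\in\{0,1\}$. Then $\|\nabla\phi(t)\|_j\lesssim\|\nabla\phi(t_0)\|_j$ for all $t,t_0\in[0,T]$.
\end{lemma}

\begin{proof}
Let $y=\sup_{[0,T]}\|\nabla\phi\|_j$. The time derivative of $\sum_{1\le|\alpha|\le j+1}\|\partial^\alpha\phi\|_0^2$ is $\mathfrak n(U)$, where
\[
\mathfrak n(V)=-2\sum_{1\le|\alpha|\le j+1}\int\partial^\alpha\phi\,[\partial^\alpha,V^u\cdot\nabla]\phi .
\]
The H\"older and Sobolev inequalities give $|\mathfrak n(V)|\lesssim\min(|\nabla V|_1,\|V\|_3)\,y^2$. By \eqref{Gb} and \eqref{H2}, $|\mathfrak n(G+H)|\lesssim(g+a^2)y^2$.

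We apply Lemma \ref{avg} to $I=\mathfrak n(W_\tau)$. By \eqref{Dcomm} and Lemma \ref{DW}, for $1\le|\alpha|\le j+1$ we have $\|\DD\partial^\alpha\phi\|_0\lesssim ay$ and $|\DD\partial^\alpha W_\tau|_0\lesssim\lt^2a^2$. So we can take $A_0=CEy^2$ and $A_1=Ca^2y^2$. Altogether $y^2\lesssim\|\nabla\phi(t_0)\|_j^2+\eta y^2$, and the lemma follows.
\end{proof}

\begin{lemma}\label{PVlem}
On $[0,T]$ we have $g\lesssim\delta$ and $b\lesssim\delta(1+E\sqrt T)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: low order.} The flow preserves volume, so $|q|_0+\|q\|_0\lesssim\delta$. Lemma \ref{transp} then gives $\|q\|_2\lesssim\delta$. Fix $t_0$, and let $\phi$ be a transported function with $\phi(t_0)\in C_c^\infty$ and $\|\nabla\phi(t_0)\|_0\le1$. Then $\|\nabla\phi\|_0\lesssim1$ on $[0,T]$, and $\int q\phi$ is constant. Hence $\|q(t_0)\|_{\dot H^{-1}}\lesssim\delta$, and $g\lesssim\delta$.

\textbf{Step 2: the angular derivative.} Let $b^*=\sup_{[0,T]}b$. Since $(\partial_t+u\cdot\nabla)\Omega q=-Z^u\cdot\nabla q$, for $\phi$ as in Step 1 we have
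\[
\frac d{dt}\int\phi\,\Omega q=\int q\,Z^u\cdot\nabla\phi .
\]
We split $Z=\Pi Z+\Omega G+\Omega H$. The last two terms contribute $O(\delta(b+aE))$. For the first one we apply Lemma \ref{avg} to $\Psi=q\,Z_\tau^u\cdot\nabla\phi$. Since $\|\DD\nabla\phi\|_0\lesssim a$, Lemma \ref{DW} allows $A_0=C\delta E$ and $A_1=C\delta aE$. As $\int_0^Ta\,dt\le\sqrt T$, we obtain
\begin{equation}\label{b1}
\sup_{[0,T]}\|\Omega q\|_{\dot H^{-1}}\lesssim\delta+\delta E\sqrt T+\delta Tb^* .
\end{equation}

\textbf{Step 3: top order.} Let $y=\sup_{[0,T]}\|q\|_{s-1}$ and $|\alpha|\le s-1$. Then
\[
\frac d{dt}\|\partial^\alpha q\|_0^2=-2\int\partial^\alpha q\,K_\alpha(U),\qquad K_\alpha(V):=[\partial^\alpha,V^u\cdot\nabla]q .
\]
The expression $K_\alpha(V)$ is bilinear in $\nabla V$ and $q$, with $|\alpha|$ derivatives in total. By \eqref{GN},
\[
\|K_\alpha(V)\|_0\lesssim[V]\,y+\|V\|_s\,\delta .
\]
So $G+H$ contributes $O\big((g+a^2)y^2+(b+aE)\delta y\big)$.

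For $W$ we apply Lemma \ref{avg} to $\Psi=\partial^\alpha q\,K_\alpha(W_\tau)$, with $A_0=CE(y^2+\delta y)$. We have $\|\DD\partial^\alpha q\|_0\lesssim ay+E\delta$. By \eqref{Dcomm}, $\DD K_\alpha(W_\tau)-K_\alpha(\DD W_\tau)$ is trilinear in $\nabla u$, $\nabla W_\tau$ and $q$, again with $|\alpha|$ derivatives in total. Hence \eqref{GN} and Lemma \ref{DW} give
\[
\|\DD K_\alpha(W_\tau)\|_0\lesssim\lt^2(a^2y+aE\delta).
\]
We can therefore take $A_1=C(ay+E\delta)^2$. Summing over $\alpha$, we find
\[
y^2\lesssim\delta^2+\eta y^2+E^2\delta^2T+\delta Tb^*y .
\]
Thus $y$ is also bounded by the right-hand side of \eqref{b1}. It follows that $b^*\lesssim\delta+\delta E\sqrt T+\eta b^*$, and we absorb the last term.
\end{proof}

\section{Proof of Proposition \ref{Boot}, II: energy estimates}\label{secE}

\begin{lemma}\label{energy}
We have $E\lesssim\eps+\int_0^Tab\,dt$.
\end{lemma}

\begin{proof}
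For $V\in\{U,\TT^mU,Z\}$, the equation \eqref{Veq} gives
\begin{equation}\label{enid}
\frac d{dt}\langle V,V\rangle=\int(N^2)'w\,(V^\zeta)^2+2\langle V,F_V\rangle .
\end{equation}
The terms containing $\mathcal C$ are $O(a^2E^2)$. All the others are exactly cubic.

\textbf{Step 1: the Sobolev norm.} We add the identities for $V=U$ and $V=\TT^mU$, and call the cubic part $\mathfrak m(U,U,U)$. By \eqref{FV}, $\mathfrak m(V_1,V_2,V_3)$ is a finite sum of terms
\[
\int\beta(z)\,\partial^{\alpha_1}V_1\,\partial^{\alpha_2}V_2\,\partial^{\alpha_3}V_3,\qquad|\alpha_1|\le s,\quad(|\alpha_2|-1)_++(|\alpha_3|-1)_+\le s-1,
\]
where $\beta$ is smooth and each $V_i$ stands for one of its components. Among the last two factors, only the components $w$ and $\zeta$ occur without a derivative. Therefore \eqref{GN} gives
\[
|\mathfrak m(V_1,V_2,V_3)|\lesssim\|V_1\|_s\big([V_2]\|V_3\|_s+\|V_2\|_s[V_3]\big).
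\]
We know that $[U]+[W]\lesssim a$, $[G+H]\lesssim g+a^2$ and $\|G+H\|_s\lesssim b+aE$. It follows that
\begin{equation}\label{replace}
|\mathfrak m(U,U,U)-\mathfrak m(W,W,W)|\lesssim(g+a^2)E^2+abE .
\end{equation}

We apply Lemma \ref{avg} to $I=\mathfrak m(W_\tau,W_\tau,W_\tau)$. Note that $\DD\beta=w\beta'$, and that the commutator in \eqref{Dcomm} does not increase the sum in \eqref{GN1}. Hence \eqref{GN1}, \eqref{Wtau} and Lemma \ref{DW} give
\begin{align*}
&\|\DD\partial^{\alpha_1}W_\tau\|_0+\|\partial^{\alpha_2}W_\tau\,\partial^{\alpha_3}W_\tau\|_0\lesssim\lt^2aE,\\
&\|\DD(\beta\,\partial^{\alpha_2}W_\tau\,\partial^{\alpha_3}W_\tau)\|_0\lesssim\lt^4a^2E .
\end{align*}
So we can take $A_0=CE^3$ and $A_1=Ca^2E^2$. On $[0,T]$ we obtain
\begin{equation}\label{en1}
\|U\|_0^2+\|\TT^mU\|_0^2\lesssim\eps^2+\eta E^2+E\int_0^Tab\,dt .
\end{equation}

\textbf{Step 2: the angular derivative.} For $V=Z$, the cubic part of \eqref{enid} is
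\[
\mathfrak m'(Z,Z,U)=\int(N^2)'\big(w(Z^\zeta)^2+2\zeta Z^\zeta Z^w\big)-2\langle Z,Z^u\cdot\nabla U\rangle .
\]
It satisfies $|\mathfrak m'(V_1,V_2,V_3)|\lesssim\|V_1\|_0\|V_2\|_0[V_3]$. Since $\|Z-\Pi Z\|_0\lesssim b+aE$, we can replace it by $\mathfrak m'(\Pi Z,\Pi Z,W)$ with the same error as in \eqref{replace}. By Lemma \ref{DW}, Lemma \ref{avg} applies to $\mathfrak m'(Z_\tau,Z_\tau,W_\tau)$ with $A_0=CE^3$ and $A_1=Ca^2E^2$. Thus $\|Z\|_0^2$ is also bounded by the right-hand side of \eqref{en1}.

\textbf{Step 3: coercivity.} By \eqref{PV}, Lemma \ref{PVlem} and $\delta T\le1$,
\[
\|\ell U\|_{s-1}\lesssim b+E^2\lesssim\eps+(\sqrt\delta+E)E .
\]
Combining this with \eqref{Tell} and the first two steps, we get $E^2\lesssim\eps^2+\eta E^2+E\int_0^Tab\,dt$. The lemma follows.
\end{proof}

\subsection{End of the proof of Proposition \ref{Boot}}
Let $A=\|a\|_{L^2[0,T]}\le1$ and $A'=\|b\|_{L^2[0,T]}$. By Lemma \ref{PVlem},
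\[
A'\lesssim\delta\sqrt T+E\delta T\lesssim\sqrt\eps+E .
\]
Proposition \ref{NF} gives
\[
W(t)=S(t)\big(U_0+\mathcal B(0)\big)-\mathcal B(t)+\int_0^tS(t-t')F(t')\,dt' .
\]
By Proposition \ref{Str}, Minkowski's inequality, \eqref{H1} and \eqref{hyp},
\begin{equation}\label{last}
\|U-G\|_{L^2W^{6,\infty}}=\|W+H\|_{L^2W^{6,\infty}}\lesssim\eps+E+AA' .
\end{equation}
Since $|G|_6\lesssim b$, it follows that $A\lesssim\eps+E+A'\lesssim\sqrt\eps+E$. Lemma \ref{energy} now gives $E\lesssim\eps+AA'\lesssim\eps+E^2$. Hence $E\lesssim\eps$ and $A+A'\lesssim\sqrt\eps$. Together with \eqref{last} and Lemma \ref{PVlem}, this proves \eqref{imp}. \qed

\appendix

\section{General estimates for the linear flow}\label{appA}

\begin{proof}[Proof of \eqref{Sinf}]
Let $\mathcal A$ be an operator such that $\mathcal A$, $[x_i,\mathcal A]$ and $[x_i,[x_l,\mathcal A]]$, for $i,l\in\{1,2\}$, have norm at most $C_{\mathcal A}$ on $H^{j+2}$. Let $\rho_y=1+|x-y|^2$. Commuting $\rho_y$ through $\mathcal A$, we see that $\rho_y^{-1}\mathcal A\rho_y$ has norm $O(C_{\mathcal A})$ on $H^{j+2}$, uniformly in $y\in\R^2$. Since $\rho_y^{-1}\in H^\infty(D)$,
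\[
|\mathcal AV|_j\lesssim\sup_y\|\rho_y^{-1}\mathcal AV\|_{j+2}\lesssim C_{\mathcal A}\sup_y\|\rho_y^{-1}V\|_{j+2}\lesssim C_{\mathcal A}|V|_{j+2}.
\]

The operators $\PP,J,\ell,\Gamma,\mathcal D$ preserve the property of having zero average in $z$. On such functions $\mathcal D^{-1}$ maps $H^n$ to $H^{n+2}$, by Poincar\'e's inequality, and $[x_i,\mathcal D^{-1}]=2\partial_i\mathcal D^{-2}$. The same is true of $\Delta^{-1}$. This proves the bound for $\GG(h-\overline h)$.

Next, $\PP\overline V$ is a horizontal divergence free field which does not depend on $z$. So $J\PP\overline V$ is a gradient, $L\overline V=0$, and $\Pi\overline V=0$. Hence $L$ and $\Pi$ only see $V-\overline V$, and they satisfy the hypothesis above with $C_{\mathcal A}\lesssim1$. The group $e^{\tau L}=S(\tau)+1-\Pi$ is uniformly bounded on $H^{j+2}$. We use the formula
\begin{equation}\label{Duh}
[\mathcal A',e^{\tau L}]=\int_0^\tau e^{(\tau-\tau')L}[\mathcal A',L]e^{\tau'L}\,d\tau'
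\end{equation}
twice, with $\mathcal A'=x_i$ and $\mathcal A'=x_l$. This gives $C_{S(\tau)}\lesssim\lt^2$.
\end{proof}

\begin{proof}[Proof of \eqref{Scomm}]
Let $\mathcal A=u\cdot\nabla$. The operators $L$ and $\Pi$ are sums of products of smooth matrices depending on $z$ and of the $L^2$-bounded operators $\mathcal K=\nabla(\dv\mathbf a\nabla)^{-1}\dv$. Here $\mathbf a$ is the identity or $\operatorname{diag}(1,1,f^2N^{-2})$. In view of \eqref{Duh}, it suffices to prove that $\|[\mathcal A,\mathcal K]F\|_0\lesssim|u|_1\|F\|_0$ for smooth $F$.

Write $\mathcal KF=\nabla\psi$, so that $\dv(\mathbf a\nabla\psi)=\dv F$. Since $\dv u=0$, every vector field $F'$ satisfies $\mathcal A\dv F'=\dv(\mathcal AF'-F'\cdot\nabla u)$. We apply this to $F$ and to $\mathbf a\nabla\psi$, and note that $|\mathcal A\nabla\psi-\nabla\mathcal A\psi|\lesssim|\nabla u||\nabla\psi|$. This gives
\[
\dv(\mathbf a\nabla\mathcal A\psi)=\dv(\mathcal AF+F''),\qquad\|F''\|_0\lesssim|u|_1\|F\|_0 .
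\]
Therefore $[\mathcal A,\mathcal K]F=\mathcal KF''+(\mathcal A\nabla\psi-\nabla\mathcal A\psi)$, and the bound follows.
\end{proof}

\section{The functions $\omega_n$ and the Strichartz estimate}\label{appB}

In this appendix $K\ge1$ is a dyadic number and $n\le2K$. The constants $c,C>0$ may change from line to line, and depend only on $f$ and $N$.

We use Cartan's estimate in the following form \cite[Lecture 11]{Le}. Let $\mathcal F$ be holomorphic on $\{|\mu|\le2eR\}$, with $|\mathcal F|\le e^{A}|\mathcal F(0)|$ and $\mathcal F(0)\ne0$, and let $0<\nu<1$. Then
\begin{equation}\label{Cartan}
|\mathcal F(\mu)|\ge\big(\nu/(15e^3)\big)^A|\mathcal F(0)|
\end{equation}
for all $|\mu|\le R$ outside a union of discs whose radii add up to at most $\nu R$.

\begin{lemma}\label{disp}
(i) For $0\le k\le4K$ we have
\[
K^{-4}k\lesssim|\omega_n'(k)|\lesssim k,\qquad|\omega_n''(k)|+|\omega_n'''(k)|\le e^{CK}.
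\]

(ii) For $0<\kappa\le2K$ and $0<\eta\le1$,
\[
\big|\{\rho\in[1/4,2]:|\omega_n''(\kappa\rho)|\le\eta\}\big|\lesssim\eta^{c/K^5}.
\]
\end{lemma}

\begin{proof}
We write $\mu=k^2$ and $\mathcal E_n(\mu)=f^2+\sigma\mu/\lambda_n(\mu)=\omega_n(k)^2$.

(i) Normalize $\varphi_n$ by $\int_0^\pi|M|\varphi_n^2=1$. Then $\lambda_n=\int(\varphi_n')^2+\mu\int\varphi_n^2$ and $\lambda_n'=\int\varphi_n^2$. Hence
\[
\sigma\mathcal E_n'=\lambda_n^{-2}\int_0^\pi(\varphi_n')^2\in[cK^{-4},C].
\]
The first claim follows, since $\omega_n'=k\mathcal E_n'/\omega_n$.

Let $y(z;\lambda,\mu)$ solve the equation in \eqref{SL} with $y(0)=0$ and $y'(0)=1$. For complex $\lambda,\mu$ of size $O(K^2)$, Gronwall's inequality for $K|y|+|y'|$ gives $|y|+|y'|\le e^{CK}$. By Cauchy's estimates, the derivatives of $y(\pi;\lambda,\mu)$ of order at most three obey the same bound. At an eigenvalue we have
\[
\partial_\lambda y(\pi)\,y'(\pi)=\int_0^\pi|M|y^2\gtrsim K^{-3},
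\]
because $y\ge z/2$ on $[0,c/K]$. So $|\partial_\lambda y(\pi)|\ge e^{-CK}$. The second claim follows by differentiating the identity $y(\pi;\lambda_n(\mu),\mu)=0$.

(ii) Consider $\mathcal A(\mu)=|M|^{-1}(-\partial_z^2+\mu)$ on $L^2((0,\pi),|M|dz)$, with Dirichlet conditions. The operator $\mathcal A(0)$ is self-adjoint, and $\|\mathcal A(\mu)-\mathcal A(0)\|\le C_1K^2$ for complex $|\mu|\le200K^2$. The eigenvalues of $\mathcal A(0)$ are simple, and the Liouville transformation gives $\lambda_j(0)=c_0j^2+O(1)$ with $c_0>0$. Therefore
\begin{equation}\label{gaps}
\lambda_{j+1}(0)-\lambda_j(0)\gtrsim j\qquad(j\ge1).
\end{equation}
Choose an integer $d\approx K^2$, $d\ge2K$, such that $\lambda_{d+1}(0)-\lambda_d(0)\ge4C_1K^2$. The circle centered at $0$ through the midpoint of this gap lies in the resolvent set of $\mathcal A(\mu)$ for all $|\mu|\le200K^2$. The associated Riesz projection is holomorphic in $\mu$ and has rank $d$, see \cite[Chapter VII]{Ka}. Let $\lambda_1(\mu),\dots,\lambda_d(\mu)$ be the enclosed eigenvalues, counted with multiplicity. They are $O(K^4)$, and for $\mu\ge0$ they are the first $d$ eigenvalues of \eqref{SL}. The polynomial
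\[
\mathsf p(\lambda,\mu)=\prod_{j\le d}(\lambda-\lambda_j(\mu))
\]
has holomorphic coefficients.

For $\mu=k^2\ge0$ we have
\begin{equation}\label{second}
\omega_j^3\omega_j''=\mathcal E_j(\mathcal E_j'+2\mu\mathcal E_j'')-\mu(\mathcal E_j')^2 .
\end{equation}
We compute $\lambda_j'$ and $\lambda_j''$ by differentiating $\mathsf p(\lambda_j(\mu),\mu)=0$, and clear the denominators. This gives
\[
\lambda_j^4\,\big(\partial_\lambda\mathsf p(\lambda_j,\mu)\big)^3\,\omega_j^3\,\omega_j''=\mathsf P(\lambda_j,\mu),
\]
where $\mathsf P$ is a fixed polynomial in $\lambda$, $\mu$ and the derivatives of $\mathsf p$ of order at most two. Define
\[
\mathcal F(\mu)=\prod_{j\le d}\mathsf P(\lambda_j(\mu),\mu).
\]
This is a symmetric polynomial in the roots of $\mathsf p$ with holomorphic coefficients, so it is holomorphic. By Cauchy's estimates, $|\mathsf P|+|\partial_\lambda\mathsf p|\le(2K)^{Cd}$ for $|\lambda|\lesssim K^4$ and $|\mu|\le100K^2$. Since $d\approx K^2$, it follows that
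\[
|\mathcal F(\mu)|\le e^{CK^5}\quad(|\mu|\le100K^2),\qquad|\mathcal F(k^2)|\le e^{CK^5}|\omega_n''(k)|\quad(0\le k\le4K).
\]
At $\mu=0$ the right-hand side of \eqref{second} equals $\sigma f^2/\lambda_j(0)$. By \eqref{gaps}, we get $|\mathcal F(0)|\ge c^{d^2}\ge e^{-CK^5}$.

We apply \eqref{Cartan} with $R=4\kappa^2$ and $A=CK^5$. It shows that $|\omega_n''(\kappa\rho)|>(c\nu)^{CK^5}$ for all $\rho\in[1/4,2]$ outside a set of measure $O(\nu)$. We choose $\nu$ so that $(c\nu)^{CK^5}=\eta$. If this requires $\nu\ge1$, the claim is trivial.
\end{proof}

A function on $\R^2$ has \emph{harmonic} $j$ if it has the form $h_0(r)e^{ij\vartheta}$ in polar coordinates.

\begin{lemma}\label{scalar}
If $h\in L^2(\R^2)$ has harmonic $j$, and $\widehat h$ is supported in $\{|\xi|\le2K\}$, then
\[
\|e^{\pm it\omega_n(|\nabla_h|)}h\|_{L^2_tL^\infty_x}\lesssim K^8\log(2+|j|)\,\|h\|_{L^2}.
\]
\end{lemma}

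\begin{proof}
We take the sign $+$ and call the solution $\psi$. For $\kappa\in2^{\mathbb Z}$, $\kappa\le2K$, let $h_\kappa$ and $\psi_\kappa$ be the parts of $h$ and $\psi$ with frequencies $\kappa/2<|\xi|\le\kappa$. For $\Lambda\in2^{\mathbb Z}$ define
\[
A_{\kappa,\Lambda}(t)=\begin{cases}\sup_{\Lambda\le\kappa|x|\le2\Lambda}|\psi_\kappa(t,x)|&\text{if }\Lambda\ge1,\\ \sup_{\kappa|x|\le2\Lambda}|\psi_\kappa(t,x)-\psi_\kappa(t,0)|&\text{if }\Lambda<1.\end{cases}
\]
We claim that
\begin{equation}\label{claim}
\|A_{\kappa,\Lambda}\|_{L^2_t}\lesssim\|h_\kappa\|_{L^2}\cdot\begin{cases}\min\big(K^2,\ e^{CK}\langle j\rangle^C\Lambda^{-c/K^5}\big)&\text{if }\Lambda\ge1,\\K^2\Lambda&\text{if }\Lambda<1.\end{cases}
\end{equation}
Both sides are unchanged if $\psi_\kappa$ is replaced by $\kappa^{-1}\psi_\kappa(t/\kappa^2,x/\kappa)$ and $\kappa$ by $1$. So in Steps 1 and 2 we consider a solution $\phi$ with frequencies in $[1/2,1]$, with $\|\phi(0)\|_{L^2}=1$, and with phase $\Theta(\rho)=\kappa^{-2}\omega_n(\kappa\rho)$. By Lemma \ref{disp}, on $[1/4,2]$ we have
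\begin{equation}\label{Theta}
|\Theta'|\gtrsim K^{-4},\qquad|\Theta''|+|\Theta'''|\le e^{CK},\qquad|\{|\Theta''|\le\eta\}|\lesssim\eta^{c/K^5}.
\end{equation}

\textbf{Step 1: the bounds that use only the group velocity.} Plancherel's theorem in $t$ gives
\[
\int|\phi(t,x)|^2dt\approx\int\Big|\int_{\mathbb S^1}e^{i\rho x\cdot e}\widehat\phi(0,\rho e)\,de\Big|^2\frac{\rho^2\,d\rho}{|\Theta'(\rho)|}.
\]
The trace inequality \cite[Theorem 7.1.26]{Ho} states that
\[
\int_{|x|\le R}\Big|\int_{\mathbb S^1}e^{ix\cdot e}\beta(e)\,de\Big|^2dx\lesssim R\,\|\beta\|^2_{L^2(\mathbb S^1)}.
\]
Hence $\int\!\int_{|x|\le R}|\partial^\alpha\phi|^2\,dxdt\lesssim_\alpha K^4R$. For $\Lambda<1$, \eqref{claim} follows from the Sobolev embedding for $\nabla\phi$ on $\{|x|\le2\}$. For $\Lambda\ge1$ we use that $|\phi|$ is radial, so that
\[
\sup_{\Lambda\le|x|\le2\Lambda}|\phi|^2\lesssim\Lambda^{-1}\int_{\Lambda\le|x|\le2\Lambda}\big(|\phi|^2+|\nabla\phi|^2\big)\,dx .
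\]
This gives the bound $K^2$ in \eqref{claim}.

\textbf{Step 2: the gain on large annuli.} Let $\Lambda\ge1$, and let $\chi_0\in C_c^\infty(1/4,2)$ be equal to $1$ on $[1/2,1]$. In terms of the Bessel function $J_j$,
\[
|\phi(t,x)|=\Big|\int e^{it\Theta(\rho)}J_j(\rho|x|)\chi_0(\rho)\phi_0(\rho)\,\rho\,d\rho\Big|,\qquad\int|\phi_0|^2\rho\,d\rho\approx1 .
\]
We linearize the supremum by a measurable choice of $|x|=r(t)\in[\Lambda,2\Lambda]$. The $TT^*$ argument and Schur's test bound the square of the left-hand side of \eqref{claim} by
\[
C\int\sup_{r,r'\in[\Lambda,2\Lambda]}|\mathcal H(t,r,r')|\,dt,\qquad\mathcal H=\int e^{it\Theta(\rho)}J_j(\rho r)J_j(\rho r')\chi_0(\rho)^2\rho\,d\rho .
\]
We apply stationary phase to $2\pi J_j(y)=\int_0^{2\pi}e^{iy\sin\vartheta}e^{-ij\vartheta}d\vartheta$, regarding $e^{-ij\vartheta}$ as the amplitude. For $y\ge1/4$ this gives
\[
J_j(y)=\sum_\pm e^{\pm iy}\beta_\pm(y),\qquad|\beta_\pm^{(l)}(y)|\lesssim\langle j\rangle^Cy^{-1/2-l}\quad(l\le2).
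\]
So $\mathcal H$ is a sum of four integrals
\[
\int e^{i(t\Theta(\rho)+y\rho)}\beta(\rho)\,d\rho,\qquad|y|\le4\Lambda,\qquad\|\beta\|_{C^2}\lesssim\langle j\rangle^C\Lambda^{-1},
\]
with $\beta$ supported in $(1/4,2)$.

If $|t|\ge CK^4\Lambda$, then two integrations by parts and \eqref{Theta} bound each integral by $e^{CK}t^{-2}\|\beta\|_{C^2}$. For any $|t|\ge1$, let $\eta=|t|^{-1/4}$, and divide $[1/4,2]$ into $O(e^{CK}/\eta)$ intervals on each of which $\Theta''$ varies by at most $\eta/2$. The intervals on which $|\Theta''|\le\eta/2$ at some point have total length $O(\eta^{c/K^5})$. By van der Corput's lemma, each of the others contributes $O((|t|\eta)^{-1/2}\|\beta\|_{C^1})$. Since $\eta^{-3/2}|t|^{-1/2}=|t|^{-1/8}$, each integral is at most $e^{CK}|t|^{-c/K^5}\|\beta\|_{C^2}$. Using the trivial bound for $|t|\le1$, we conclude that
\[
\int\sup_{r,r'}|\mathcal H|\,dt\lesssim e^{CK}\langle j\rangle^C\Lambda^{-c/K^5}.
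\]
This completes the proof of \eqref{claim}.

\textbf{Step 3: summation.} Let $R\le|x|\le2R$ with $R\in2^{\mathbb Z}$, and put $\Lambda=\kappa R$ for each $\kappa$. We obtain
\[
|\psi(t,x)|\le\sup_{\kappa_0}\Big|\sum_{\kappa\le\kappa_0}\psi_\kappa(t,0)\Big|+\sum_\Lambda\Big(\sum_\kappa A_{\kappa,\Lambda}(t)^2\Big)^{1/2},
\]
and the right-hand side does not depend on $x$. Since $\omega_n$ is monotone, the sums in the first term are partial Fourier integrals of $t\mapsto\psi(t,0)$. By the Carleson--Hunt theorem \cite{Ca,Hu}, the maximal partial Fourier integral is bounded on $L^2(\R)$. Plancherel's theorem and the bound $|\omega_n'(k)|\gtrsim K^{-4}k$ give $\|\psi(\cdot,0)\|_{L^2}\lesssim K^2\|h\|_{L^2}$. By \eqref{claim}, the $L^2_t$ norm of the second term is at most $C\|h\|_{L^2}$ times
\[
K^2+\sum_{\Lambda\ge1}\min\big(K^2,e^{CK}\langle j\rangle^C\Lambda^{-c/K^5}\big)\lesssim K^2\cdot K^5\big(K+\log\langle j\rangle\big).\qedhere
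\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Str}]
Suppose first that $V$ is a complex valued wave with $R_\vartheta V=e^{ij\vartheta}V$. Let $V^\pm_{K,n}$ be its projection on the modes $e_n^\pm(\xi)$ with $K\le n+|\xi|<2K$. These projections commute with rotations. By Lemma \ref{modes}, \eqref{Tell} and interpolation,
\[
\|V^\pm_{K,n}\|_7\lesssim K^7\|V^\pm_{K,n}\|_0,\qquad\sum_{K,n,\pm}K^{32}\|V^\pm_{K,n}\|_0^2\lesssim\|V\|_{16}^2 .
\]
Fix $z$ and $|\alpha|\le7$. Each component of $\partial^\alpha V^\pm_{K,n}(\cdot,z)$ is a sum of functions of harmonics $j'$ with $|j'-j|\le8$. Under $S(t)$ it evolves by $e^{\pm it\omega_n(|\nabla_h|)}$. We apply Lemma \ref{scalar}, integrate in $z$, and use the embedding $H^1_z\subset L^\infty_z$. This gives
\begin{equation}\label{harm}
\|S(t)V\|_{L^2W^{6,\infty}}\lesssim\log(2+|j|)\sum_{K,\pm}\sum_{n\le2K}K^{15}\|V^\pm_{K,n}\|_0\lesssim\log(2+|j|)\|V\|_{16}.
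\end{equation}

Now let $\|F\|_X\le1$, and write $F=\sum_jF_j$ with $R_\vartheta F_j=e^{ij\vartheta}F_j$. The sum is orthogonal in every Sobolev space. For $l\ge0$, we take $\vartheta=2^{-l}$ in the definition of $X$ and find
\[
\sum_{2^l\le|j|<2^{l+1}}\|F_j\|_{-2}^2\lesssim2^{-3l/2}.
\]
We have $16\le\frac34(-2)+\frac14(s-2)$. By interpolation with $H^{s-2}$ and the Cauchy--Schwarz inequality,
\[
\sum_{2^l\le|j|<2^{l+1}}\|F_j\|_{16}\lesssim2^{l/2}2^{-9l/16}=2^{-l/16}.
\]
We apply \eqref{harm} to each $\Pi F_j$ and sum over $j$.
\end{proof}

\end{document}
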